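\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\C}{\mathbf C}
\newcommand{\G}{\mathbf G}
\newcommand{\K}{\mathbf K}
\newcommand{\M}{\mathbf M}
\newcommand{\U}{\mathbf U}
\newcommand{\V}{\mathbf V}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nul}{\mathbf 0}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
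\newcommand{\cT}{\mathcal T}
\newcommand{\ISP}[1]{\operatorname{\mathbb{ISP}}(#1)}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\yes}{\mathsf{yes}}
\newcommand{\no}{\mathsf{no}}
\newcommand{\on}{\mathsf{on}}
\newcommand{\off}{\mathsf{off}}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\emptyset}{\varnothing}

\begin{document}

\title{Dualizability of automatic algebras is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McNulty asked which finite automatic algebras are dualizable. We answer this
completely when the letters commute, extending the letter-affine theorem of
Bentz, Davey, Pitkethly and Willard to a necessary and sufficient condition.
We then show that no effective answer exists in general. From an invertible
Mealy automaton we build a finite automatic algebra that is dualizable if and
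only if the associated transformation has finite order. Hence dualizability of
finite algebras is undecidable. We also give an eight-element automatic algebra
that is dualizable and inherently non-finitely based.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Problem~6 on McNulty's list~\cite{McN} asks for a description of the dualizable
finite automatic algebras. In this paper we give such a description for the
algebras whose letters commute, and we prove that there can be no effective one
in general.

An \emph{automatic algebra} is a groupoid
$\M=\langle Q\cup\Sigma\cup\{\nul\};\cdot\rangle$ built from a partial automaton
with states $Q$ and letters $\Sigma$. The product $qa$ is the state to which the
letter $a$ takes the state $q$, and every product not defined in this way
is~$\nul$.

The problem was taken up by Bentz, Davey, Pitkethly and Willard~\cite{BDPW}.
Their main theorem \cite[Theorem~5.2]{BDPW} says that $\M$ is dualizable if it
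is \emph{letter-affine}, that is, if on each component the letters act as a coset
of a subgroup of an abelian permutation group. They also proved a partial
converse \cite[Theorem~7.2]{BDPW} and settled the cases $\abs\Sigma=1$ and
$\abs Q=2$. We know of no later progress on the problem. Our first result
(Theorem~\ref{thm:comm}) characterizes dualizability, by a finite test, for all
automatic algebras with commuting letters. The letters need not be permutations,
or even everywhere defined. The letter-affine theorem and its partial converse
are both special cases, and the test is passed by algebras that share their
quasi-variety with no letter-affine algebra (Example~\ref{ex:nine}).

Davey, Idziak, Lampe and McNulty~\cite{DILM} asked whether every dualizable
finite algebra has a finitely based equational theory. The question is recorded
as open in~\cite{BDPW}, where all the dualizable examples are finitely based.
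Two non-commuting letters are enough to answer it: we give an eight-element
automatic algebra that is dualizable and inherently non-finitely based
(Theorem~\ref{thm:infb}).

Our main result (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}) is that
\emph{no algorithm decides whether a finite automatic algebra is dualizable}.
In particular, this solves the Decidability Problem for Dualizability of finite
algebras; see \cite[p.~viii]{PD}, \cite{Hav} and~\cite{Moore} for that problem.
Dualizability is decidable for algebras in congruence-distributive varieties, by
Davey, Heindorf and McKenzie~\cite{DHM} and Mar\'oti~\cite{Mar}. The closest
negative results that we know are due to Moore. He proved that finite
relatedness is undecidable~\cite{Moore}, and announced that finite dualizability
of \emph{partial} algebras is undecidable~\cite{MooreAbs}. We reduce from the
order problem for automaton groups, which was shown to be undecidable by
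Gillibert~\cite{Gil} and by Bartholdi and Mitrofanov~\cite{BM}.

\begin{notation}
Products are bracketed from the left. So, for a word $v=a_1\dotsm a_n$, the
expression $qv$ means $(\dotsm(qa_1)\dotsm)a_n$, and $qv^2$ means $qvv$. An
element of a groupoid $\A$ is a \emph{product} if it lies in
$AA=\{ab\mid a,b\in A\}$. When the states and letters of an automaton are named
by group or field elements, we take disjoint copies; the default element $\nul$
is never a state or a letter.
\end{notation}

\section{Tools for proving and refuting dualizability}\label{sec:tools}

In this section we collect the facts that we need from duality theory, for which
the standard reference is~\cite{CD}. We then reduce our dualizability proofs to
a question about strongly connected automata.

Let $\M$ be a finite algebra and let $\A\in\ISP\M$. Give
$D(\A):=\hom(\A,\M)$ the topology inherited from $M^A$, and consider a map
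$f\colon D(\A)\to M$. An element $a\in A$ is a \emph{witness} for a set
$Y\subseteq D(\A)$ if $f(x)=x(a)$ for all $x\in Y$. The map $f$ is an
\emph{evaluation} if $D(\A)$ has a witness, and is \emph{$k$-locally an
evaluation} if each set of size at most $k$ has a witness. Following~\cite{BDPW},
we call $\M$ \emph{$k$-dualizable} if, for finite $\A$, every map that is
$k$-locally an evaluation is an evaluation.

\begin{lemma}[{\cite[2.2.11, 10.5.1]{CD}}]\label{lem:standard}
Let $\M$ be a finite algebra.
\begin{enumerate}
\item If $\M$ is $k$-dualizable for some $k$, then $\M$ is dualizable.
\item Assume that $\M$ is dualizable and that $\A\in\ISP\M$. If
$f\colon D(\A)\to M$ is continuous and every finite subset of $D(\A)$ has a
witness, then $f$ is an evaluation.
\end{enumerate}
\end{lemma}

\begin{lemma}[{see \cite[Lemma 7.1]{BDPW}}]\label{lem:ghost}
Let $\M$ be finite, let $\A\le\M^I$ and let $A_0\subseteq A$ be infinite.
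Assume there is $\nu\in\mathbb N$ such that every $x\in D(\A)$ takes exactly one
value more than $\nu$ times on $A_0$. Let $\gamma(i)$ be this value for the
$i$th projection. If $\gamma\notin A$, then $\M$ is non-dualizable.
\end{lemma}

\begin{lemma}[{\cite[Corollary 3.9]{BDPW}}]\label{lem:letter}
Let $\M$ be a finite automatic algebra and let $\A\in\ISP\M$ be finite. If
$f\colon D(\A)\to M$ is $3$-locally an evaluation and takes a value in $\Sigma$,
then $f$ is an evaluation.
\end{lemma}

\begin{definition}
An \emph{automaton} is a pair $\C=(C,\Gamma)$ of non-empty sets, of states and
letters, with an everywhere defined action $C\times\Gamma\to C$. We write
$\C^\circ$ for its automatic algebra. A \emph{morphism} $x$ of automata sends
states to states and letters to letters, and satisfies $x(us)=x(u)x(s)$. An
automaton is \emph{strongly connected} if each state can be taken to each other
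state by a word. A \emph{subautomaton} of an automatic algebra $\M$ is an
automaton $(C,\Gamma)$ with $C\subseteq Q$, $\Gamma\subseteq\Sigma$ and
$C\Gamma\subseteq C$. A \emph{block} of $\M$ is a strongly connected
subautomaton.
\end{definition}

\begin{lemma}\label{lem:homs}
Let $\M$ be an automatic algebra.
\begin{enumerate}
\item Let $N$ be a set of non-products in a groupoid $\A$, and let $a\in\Sigma$.
The map sending $N$ to $a$ and everything else to $\nul$ is a homomorphism
$\A\to\M$.
\item Let $\U=(U,S)$ be strongly connected. Each homomorphism
$x\colon\U^\circ\to\M$ either sends $U$ to $\nul$ or restricts to a morphism from
$\U$ onto a block of $\M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because all products of elements of $\{a,\nul\}$ equal $\nul$.
For (2), assume $x(u_0)\ne\nul$. For all $u\in U$ and $s\in S$ there is a word
$v$ with $usv=u_0$. So $x(u)\in Q$ and $x(s)\in\Sigma$, and the claim follows.
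\end{proof}

\begin{definition}
A finite set $\cB$ of finite automata has the \emph{Helly property} if there is
a constant $k$ for which the following holds. Let $\U$ be a finite strongly
connected automaton, and let $f$ assign to each morphism $x\colon\U\to\C$, with
$\C\in\cB$, a state $f(x)$ of $\C$. If each set of at most $k$ morphisms has a
witness in $U$, then the set of all morphisms has a witness in $U$.
\end{definition}

The first and last steps of the next proof adapt ideas from the proof of
\cite[Theorem 5.2]{BDPW}.

\begin{theorem}\label{thm:reduce}
Let $\M$ be a finite automatic algebra and let $\cB$ be a non-empty set of
subautomata of $\M$. Assume that
\begin{itemize}
\item[(a)] the homomorphisms $\M\to\C^\circ$, for $\C\in\cB$, separate the
points of $M$,
\item[(b)] there is $\omega\ge1$ such that $qv^\omega a=qa$ for all
$(C,\Gamma)\in\cB$, all $q\in C$, all $v\in\Gamma^*$ and all $a\in\Gamma$, and
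\item[(c)] $\cB$ has the Helly property.
\end{itemize}
Then $\M$ is $k'$-dualizable for some $k'$.
\end{theorem}
\begin{proof}
Let $k\ge2$ be a Helly constant for $\cB$. Let $\A\in\ISP\M$ be finite and let
$f\colon D(\A)\to M$ be $(k+2)$-locally an evaluation. If $f$ is constantly
$\nul$, then it is evaluation at any element of the form $aa$. So, by
Lemma~\ref{lem:letter}, we can assume that $f$ takes its values in
$Q\cup\{\nul\}$ and is not constantly $\nul$.

Call $x\in D(\A)$ \emph{pure} if it maps into $\C^\circ$ for some $\C\in\cB$.
For each $x\in D(\A)$ and each $\psi\colon\M\to\C^\circ$, a witness for
$\{x,\psi\circ x\}$ shows that $f(\psi\circ x)=\psi(f(x))$. So, by (a), the map
$f$ differs from $\nul$ on some pure homomorphism, and it is enough to find a
witness for the set of pure homomorphisms.

Call a pair $(P,S)$ of disjoint subsets of $A$ \emph{admissible} if $S$ contains
no products and
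\[
ab\in P\iff a\in P\text{ and }b\in S,\qquad\text{for all }a,b\in A.
\]
For pure $x$, the pair $(P_x,S_x):=(x^{-1}(Q),x^{-1}(\Sigma))$ is admissible.
Intersections of admissible pairs are admissible. If $(P,S)$ is admissible and
$(C,\Gamma)\in\cB$, then any maps $P\to C$ and $S\to\Gamma$ that respect the
action extend to a pure homomorphism taking the value $\nul$ elsewhere.

\smallskip
\emph{Step 1.} Choose a pure $w$ with $f(w)\ne\nul$ and with
$\abs{P_w}+\abs{S_w}$ minimal. Put $(P,S):=(P_w,S_w)$. Let $x$ be pure with
$f(x)\ne\nul$, and let $w'$ agree with $w$ on $(P\cap P_x)\cup(S\cap S_x)$ and
be $\nul$ elsewhere. A witness for $\{w,x,w'\}$ lies in $P\cap P_x$, and so
$f(w')\ne\nul$. By minimality,
\begin{equation}\label{eq:support}
P\subseteq P_x\quad\text{and}\quad S\subseteq S_x.
\end{equation}
Moreover, the set $P$ is \emph{connected}: it cannot be partitioned into two
non-empty sets $P_1$, $P_2$ that are closed under $S$. Otherwise $(P_1,S)$ and
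$(P_2,S)$ are admissible. Let $w_1$, $w_2$ be the corresponding restrictions of
$w$. A witness for $\{w,w_1,w_2\}$ gives $f(w_i)\ne\nul$ for some $i$, which
contradicts minimality.

Let $\delta\in D(\A)$ send all non-products to a fixed letter and all products
to $\nul$. As $f(\delta)\notin\Sigma$, we have $f(\delta)=\nul$. So a witness for
any set containing $w$ and $\delta$ lies in $P\cap AA=PS$. In particular, the
set $S$ is non-empty and $(P,S)$ is an automaton.

\smallskip
\emph{Step 2.} Identify two states of $(P,S)$ if no morphism into a member of
$\cB$ distinguishes them. Write $[r]$ for the class of $r$, and let
$U:=\{[r]\mid r\in PS\}$. By (b), we have $[rv^\omega s]=[rs]$ for all $r\in P$,
$v\in S^*$ and $s\in S$. Hence $[rs]v^\omega s^\omega=[rs]$, and so reachability
is an equivalence relation on $U$. Also $[rs]s^{\omega-1}s'=[rs']$, so the
reachability class of $[rs]$ depends only on $r$. This class is unchanged when
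$r$ is multiplied by a letter. As $P$ is connected, it follows that
$\U:=(U,S)$ is strongly connected.

Fix $s_0\in S$. Define $\phi\colon P\to U$ by $\phi(r):=[r]$ for $r\in PS$, and
$\phi(r):=[rs_0^\omega]$ otherwise. Then $\phi(rs)=\phi(r)s$. So each morphism
$\xi$ from $\U$ to a member of $\cB$ gives a pure homomorphism $\hat\xi$, equal
to $\xi\circ\phi$ on $P$, to $\xi$ on $S$, and to $\nul$ elsewhere. Any $k$ of
these homomorphisms, together with $w$ and $\delta$, have a witness, and it lies
in $PS$. By (c), there is $r\in PS$ with $f(\hat\xi)=\hat\xi(r)$ for all $\xi$.

Now let $x$ be pure with $f(x)\ne\nul$. By \eqref{eq:support}, it induces a
morphism $\xi$ on $\U$, and $\hat\xi$ agrees with $x$ on $PS$. A witness for
$\{w,\delta,x,\hat\xi\}$ gives $f(x)=f(\hat\xi)=x(r)$.

\smallskip
\emph{Step 3.} Choose $s\in S$ with $r\in Ps$, and a word $e$ over $S$ that
contains every letter of $S$. Put $a:=re^\omega s^\omega$ and let $x$ be pure. If
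$f(x)\ne\nul$, then $x(a)=x(r)=f(x)$, by \eqref{eq:support} and (b). It remains
to show that $x(a)\ne\nul$ implies $f(x)\ne\nul$. If $x(a)\ne\nul$, then
$r\in P_x$ and $S\subseteq S_x$. So both $P\cap P_x$ and $P\setminus P_x$ are
closed under $S$, and therefore $P\subseteq P_x$. A witness for $\{w,x\}$ now
gives $f(x)\ne\nul$.
\end{proof}

\section{Commuting letters}\label{sec:comm}

In this section we characterize dualizability for the finite automatic algebras
with \emph{commuting letters}, that is, those satisfying $xyz\approx xzy$. As
in~\cite{BDPW}, a letter $a$ acts as \emph{whiskery cycles} if, for each
$q\in Q$, there is $n\ge1$ with $qa^{n+1}=qa$. In a dualizable automatic algebra,
every letter acts as whiskery cycles \cite[Theorem~2.5]{BDPW}.

Let $(C,\Gamma)$ be a finite strongly connected automaton with commuting letters.
For $a\in\Gamma$, the set $Ca$ is closed under $\Gamma$ and so equals $C$. Thus
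the letters generate a transitive abelian group $G$ of permutations of $C$, which
must be regular. We identify $C$ with $G$, written additively, so that each
letter $a$ acts by adding an element $\bar a\in G$. We write the automaton as
$(G,\Gamma)$, put $\bar\Gamma:=\{\bar a\mid a\in\Gamma\}$, and call
$H:=\langle\bar a-\bar b\mid a,b\in\Gamma\rangle$ its \emph{difference group}.

\begin{definition}\label{def:cosets}
A set $\cB$ of such automata \emph{has enough cosets} if the following holds. For
each $(G,\Gamma)\in\cB$, with difference group $H$, and each non-zero $d\in H$,
there are $(G',\Gamma')\in\cB$ and group homomorphisms $\phi\colon G\to G'$ and
$\psi\colon H\to G'$ such that
\[
\phi(\bar\Gamma)+\psi(H)\subseteq\bar\Gamma'\quad\text{and}\quad\psi(d)\ne0.
\]
\end{definition}

\begin{theorem}\label{thm:comm}
A finite automatic algebra with commuting letters is dualizable if and only if
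every letter acts as whiskery cycles and its set of blocks has enough cosets.
\end{theorem}

The two directions rest on the following two lemmas.

\begin{lemma}\label{lem:abelian}
If a finite set $\cB$ has enough cosets, then it has the Helly property.
\end{lemma}
\begin{proof}
List the members of $\cB$ as $(G_i,\Gamma_i)$, with difference groups $H_i$, and
put $n:=\sum_i\abs{G_i}\abs{H_i}$. We show that $3n$ is a Helly constant. Let
$\U=(U,S)$ and $f$ be given. After identifying the states that no morphism
distinguishes, we can assume that the letters of $\U$ commute. So $U$ is a
finite abelian group generated by $\bar S$.

Let $X_i$ be the set of group homomorphisms $\xi\colon U\to G_i$ with
$\xi(\bar S)\subseteq\bar\Gamma_i$. On states, the morphisms into
$(G_i,\Gamma_i)$ are exactly the translates of the members of $X_i$. For each $i$
with $X_i\ne\emptyset$, fix $\xi_i\in X_i$. Then $\xi-\xi_i$ maps into $H_i$, for
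all $\xi\in X_i$.

Consider any homomorphism $\eta\colon U\to H_i$. For each non-zero $d\in H_i$,
choose $\phi_d$ and $\psi_d$ as in Definition~\ref{def:cosets}. Then
$\phi_d\circ\xi_i+\psi_d\circ\eta$ belongs to some $X_j$. The kernels of the
maps $\psi_d$ intersect trivially. So $\eta(u)$ is determined by the values at
$u$ of $\xi_i$ and of these $\abs{H_i}-1$ morphisms.

Write $\widehat G:=\hom(G,\mathbb Q/\Z)$. Let $\Xi$ be the subgroup of
$\widehat U$ generated by all the maps $\chi\circ\xi$ with
$\chi\in\widehat G_i$ and $\xi\in X_i$. Collecting terms, each $\theta\in\Xi$ can
be written as
\[
\theta=\sum_{i:\,X_i\ne\emptyset}\Bigl(\chi_i\circ\xi_i+
\sum_{\chi\in\widehat G_i}\chi\circ\eta_{i,\chi}\Bigr),
\]
with $\chi_i\in\widehat G_i$ and $\eta_{i,\chi}\in\hom(U,H_i)$. So there is a set
$Y_\theta$ of at most $n$ morphisms whose values at $u$ determine $\theta(u)$.
Define $\Phi(\theta):=\theta(u)$, where $u$ is any witness for $Y_\theta$. A
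witness for $Y_\theta\cup Y_{\theta'}\cup Y_{\theta+\theta'}$ shows that $\Phi$
is additive. Thus $\Phi$ extends to a character of $\widehat U$, and so there is
$u_0\in U$ with $\Phi(\theta)=\theta(u_0)$ for all $\theta\in\Xi$.

Finally, let $x$ be a morphism, say a translate of $\xi\in X_i$, and let
$\chi\in\widehat G_i$. If $u$ is a witness for $\{x\}\cup Y_{\chi\circ\xi}$, then
$\chi(\xi(u))=\chi(\xi(u_0))$ and so $\chi(f(x))=\chi(x(u_0))$. As $\chi$ was
arbitrary, we get $f(x)=x(u_0)$.
\end{proof}

\begin{lemma}\label{lem:necessary}
Let $\M$ be a finite automatic algebra with commuting letters. If its set of
blocks does not have enough cosets, then $\M$ is non-dualizable.
\end{lemma}
\begin{proof}
Assume that Definition~\ref{def:cosets} fails for $(G,\Gamma)$ and $d\in H$.
Discarding repeated letters, we can take $\Gamma\subseteq G$. Let
$I:=\{0,1,2,\dots\}$. For $h\in G$, let $\underline h\in G^I$ be the constant
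sequence, and let $h_i\in G^I$ be $h$ at $i$ and zero elsewhere. Call
$u\in G^I$ \emph{balanced} if it has an eventually constant value $h$ and
$\sum_i(u(i)-h)=0$. Let $S$ be the set of balanced members of $\Gamma^I$, and
let $U$ be the subgroup of $G^I$ that they generate. Then $\U=(U,S)$ is strongly
connected, and we regard $\U^\circ$ as a subalgebra of $\M^I$.

All members of $U$ are balanced, and $U$ contains the constant sequences. It also
contains $h_i-h_0$, for all $h\in H$ and $i\ge1$. To see this, let
$a,b\in\Gamma$ and choose a set $F$ of $\abs G-1$ indices that avoids $0$ and
$i$. The sequence that is $b$ on $F\cup\{i\}$ and $a$ elsewhere is in $S$. So is
the corresponding sequence for $F\cup\{0\}$, and their difference is
$(b-a)_i-(b-a)_0$.

We apply Lemma~\ref{lem:ghost} with $A_0:=\{d_i-d_0\mid i\ge1\}$ and
$\nu:=\abs H\abs M^{\abs H}$. The element $\gamma=-d_0$ is not balanced, so it is
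not in $\U^\circ$. Let $x\colon\U^\circ\to\M$ be a homomorphism. By
Lemma~\ref{lem:homs}, we can assume that $x$ maps $\U$ onto a block
$(G',\Gamma')$. On $U$ it is then a translate of a group homomorphism
$\xi\colon U\to G'$ with $\xi(S)\subseteq\bar\Gamma'$. Define
$\psi_i\colon H\to G'$ by $\psi_i(h):=\xi(h_i-h_0)$. There are at most
$\abs M^{\abs H}$ different maps $\psi_i$.

Suppose that $x$ takes two values more than $\nu$ times on $A_0$. Then there are
disjoint sets $J$ and $K$ of $\abs H$ positive indices on which $\psi_i$ is
constant, say equal to $\psi_J$ and $\psi_K$, with $\psi_J(d)\ne\psi_K(d)$. Let
$a\in\Gamma$ and $h\in H$. The set $\Gamma-a$ contains $0$ and generates $H$, so
each element of $H$ is a sum of $\abs H$ of its members. Hence there is $s\in S$
that equals $a$ off $J\cup K$ and satisfies $\sum_{i\in J}(s(i)-a)=h$ and
$\sum_{i\in K}(s(i)-a)=-h$. We get
\[
\xi(\underline a)+(\psi_J-\psi_K)(h)=\xi(s)\in\bar\Gamma'.
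\]
So the maps $\phi(g):=\xi(\underline g)$ and $\psi:=\psi_J-\psi_K$ satisfy
Definition~\ref{def:cosets}, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
The conditions are necessary, by \cite[Theorem 2.5]{BDPW} and
Lemma~\ref{lem:necessary}. Now assume that they hold. If all products equal
$\nul$, then $\M$ is a zero-semigroup and is dualizable \cite[Remark~3.5]{BDPW}.
Otherwise, we apply Theorem~\ref{thm:reduce} to the set of all blocks. Condition
(b) holds because letters permute blocks, and (c) holds by
Lemma~\ref{lem:abelian}. It remains to check (a).

Choose $\omega\ge1$ with $qa^{\omega+1}=qa$ for all $q\in Q$ and $a\in\Sigma$.
For each product $q\ne\nul$, put
\[
\Gamma_q:=\{a\in\Sigma\mid qa^\omega=q\}\ne\emptyset
\quad\text{and}\quad C_q:=q\Gamma_q^*.
\]
As the letters commute, the word $v^\omega$ fixes $C_q$ pointwise, for each
$v\in\Gamma_q^*$. So $(C_q,\Gamma_q)$ is a block. Let $e_q$ be the product of the
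words $a^\omega$ with $a\in\Gamma_q$. For $r\in Q$ and $a\in\Sigma$, we have
\[
rae_q\in C_q\iff re_q\in C_q\text{ and }a\in\Gamma_q.
\]
Indeed, if $rae_q\in C_q$, then $a^\omega$ fixes this state and therefore fixes
$q$. So $a\in\Gamma_q$ and $re_q=rae_qa^{\omega-1}\in C_q$. The converse is
clear. We can therefore define a homomorphism
$\psi_q\colon\M\to(C_q,\Gamma_q)^\circ$ by fixing $\Gamma_q$, sending $r\in Q$ to
$re_q$ whenever $re_q\in C_q$, and sending everything else to $\nul$.

The map $\psi_q$ separates $q$ from $\nul$. If $q,r\ne\nul$ are products
separated by neither $\psi_q$ nor $\psi_r$, then $q=re_q$ and $r=qe_r$, whence
$q=qe_re_q=qe_qe_r=r$. Each non-product is separated from all other elements by
Lemma~\ref{lem:homs}(1). So (a) holds.
\end{proof}

\begin{remark}
Assume that $\M$ is letter-affine. Each block lies in a component, and we can
take $\phi$ and $\psi$ to be the inclusions into the group of that component.
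This gives \cite[Theorem~5.2]{BDPW}. On the other hand,
Definition~\ref{def:cosets} forces $\bar\Gamma'$ to contain a coset of the
non-trivial group $\langle\psi(d)\rangle$. Taking $d=\bar b-\bar c$, for letters
$b$ and $c$ that act differently, gives \cite[Theorem~7.2]{BDPW}.
\end{remark}

\begin{example}\label{ex:nine}
The automatic algebra of $(\Z_9,\{1,4\})$ is non-dualizable, since its difference
group has order $3$ and it has only two letters. Now adjoin a disjoint copy of
$(\Z_3,\Z_3)$, leaving each letter undefined on the other automaton. The
resulting algebra is dualizable: every difference group has order $1$ or $3$, and
we can take $G'=\Z_3$ and $\phi=0$. But every morphism from $(\Z_9,\{1,4\})$ to a
letter-affine block identifies the states $0$ and $3$. So, by
Lemma~\ref{lem:homs}(2), no letter-affine algebra generates the same
quasi-variety.
\end{example}

\section{A dualizable algebra with no finite basis}\label{sec:infb}

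In this section we answer the question from~\cite{DILM}. We begin with some
functions on words that will also be used in the next section.

Let $p$ be an odd prime, let $\F$ be the field with $p$ elements, and let $S$ be
a non-empty set. Extend each map $c\colon S\to\F^\times$ multiplicatively to
$S^*$, and define
\[
t_c(s_1\dotsm s_n):=\sum_{i=0}^{n-1}c(s_1\dotsm s_i).
\]
Then $t_c(vw)=t_c(v)+c(v)t_c(w)$. Call a word \emph{neutral} if the number of
occurrences of each letter is a multiple of $p-1$. A neutral word $w$ has even
length and satisfies $c(w)=1$ for all $c$. The following result is proved in the
appendix.

\begin{proposition}\label{prop:indep}
If $c$ is constant with a value other than $1$, then $t_c$ vanishes on neutral
words. If $S$ is finite, then the values $t_c(w)$ for all the remaining maps $c$
can be prescribed arbitrarily and simultaneously, with $w$ neutral.
\end{proposition}

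A finite algebra is \emph{inherently non-finitely based} if it belongs to no
finitely based locally finite variety. Such an algebra is not itself finitely
based.

\begin{theorem}\label{thm:infb}
Let $\M$ be the automatic algebra with states $q_0,q_1,q_2,r_0,r_1$ and with two
letters, acting as the permutations $(q_0\ q_1\ q_2)$ and
$(q_0\ q_2)(r_0\ r_1)$. Then $\M$ is dualizable and inherently non-finitely based.
\end{theorem}
\begin{proof}
Take $p=3$ and name the two letters $1$ and $-1$. The components of $\M$ are the
automaton $\V$ with state set $\F$ and action $y\cdot a=a(y+1)$, and the
automaton $\G$ with state set $\F^\times$ and action by multiplication.

\smallskip
\emph{Step 1: $\M$ is dualizable.} The set $\{\V,\G\}$ clearly satisfies (a) and
(b) of Theorem~\ref{thm:reduce}. For (c), let $k\ge3$ be a Helly constant for
$\{\G\}$, which exists by Lemma~\ref{lem:abelian}. Given $\U=(U,S)$ and $f$,
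choose a witness $u_0$ for all the morphisms into $\G$.

Let $x\colon\U\to\V$ be a morphism that acts on letters as $c$. Induction on the
length of $w$ gives $x(u_0w)=c(w)(x(u_0)+t_c(w))$. We claim that
$\kappa:=f(x)-x(u_0)$ depends only on $c$. Let $x'\ne x$ also act on letters as
$c$. The function $y:=x-x'$ on $U$ satisfies $y(us)=y(u)c(s)$, so it is nowhere
zero and defines a morphism into $\G$. A witness for $\{x,x',y\}$ gives
$f(x)-f(x')=f(y)=x(u_0)-x'(u_0)$, as claimed. If $c$ is constantly $-1$, then one
choice for $x$ is constantly $1$ on states, and so $\kappa=0$.

By Proposition~\ref{prop:indep}, there is a neutral word $w$ such that
$t_c(w)=f(x)-x(u_0)$ for all these morphisms $x$. Then $u_0w$ is a witness for
all morphisms into $\V$ and $\G$.

\smallskip
\emph{Step 2: $\M$ is inherently non-finitely based.} For each $n\ge1$, we
construct an algebra that is not locally finite but whose $n$-generated
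subalgebras lie in $\ISP\M$. Such an algebra satisfies every equation of $\M$ in
at most $n$ variables, so this suffices. The construction is modelled on the
familiar reason that lamplighter groups are not finitely presented~\cite{Bau}.

Let $\Pi:=\Z_2^{n+1}$, with standard basis $e_0,\dots,e_n$. Let $L$ be the group
with generators $\ell_\pi$ of order $3$, for $\pi\in\Pi$, subject to the
relations that $\ell_\pi$ and $\ell_{\pi'}$ commute unless $\pi$ and $\pi'$
differ in every coordinate. So $L$ is a direct product of $2^n$ copies of the
free product $\Z_3*\Z_3$. Let $\mathbf L$ be the automaton with state set
$\Pi\times L$, letters $e_0,\dots,e_n$ and action
\[
(\pi,\lambda)\cdot e_i:=(\pi+e_i,\lambda\ell_\pi).
\]
The word $(e_0\dotsm e_n)^2$ takes $(0,\lambda)$ to $(0,\lambda\mu)$, where one
coordinate of $\mu$ is $\ell_0\ell_{(1,\dots,1)}$. This element has infinite
order, so $\mathbf L^\circ$ is not locally finite.

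For each group homomorphism $c\colon\Pi\to\F^\times$, let $c_*\colon L\to(\F;+)$
be the homomorphism with $c_*(\ell_\pi)=c(\pi)$. Together with
$e_i\mapsto c(e_i)$, the maps
\[
(\pi,\lambda)\mapsto c(\pi)\quad\text{and}\quad
(\pi,\lambda)\mapsto c(\pi)c_*(\lambda)
\]
are morphisms into $\G$ and $\V$. The maps $c$ form a basis for $\F^\Pi$. So
these morphisms jointly determine $\pi$ and the image of $\lambda$ in the
abelianization of $L$.

An $n$-generated subalgebra $\mathbf N$ of $\mathbf L^\circ$ contains a set $J$ of
at most $n$ letters. On an orbit of $J$, one coordinate of $\pi$ is constant. So
$\lambda$ stays in a left coset of a subgroup generated by commuting elements
$\ell_\pi$, and this subgroup is finite and embeds into the abelianization. Thus
the orbits are finite, the states of $\mathbf N$ form a union of orbits, and the
morphisms above separate the states within each orbit. Restricting the morphisms
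to $J$ and one orbit, and sending all other states to $\nul$, gives homomorphisms
$\mathbf N\to\M$. With Lemma~\ref{lem:homs}(1), we conclude that
$\mathbf N\in\ISP\M$.
\end{proof}

\section{Undecidability}\label{sec:undec}

In this section we encode the order problem for automaton groups in the
dualizability problem for automatic algebras.

\begin{definition}
A \emph{transducer} $\cR$ over a finite non-empty alphabet $\Lambda$ consists of
a finite set $T$ of states, an initial state $\tau_0\in T$, and a set of
\emph{transitions} $(\tau,a,b,\tau')\in T\times\Lambda\times\Lambda\times T$.
Such a transition reads $a$, writes $b$ and moves from $\tau$ to $\tau'$. The
transducer is an \emph{invertible Mealy automaton} if, from each state, each
symbol is read by exactly one transition and written by exactly one transition.
Starting at $\tau_0$, it then defines a permutation of $\Lambda^*$ that preserves
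lengths and prefixes.
\end{definition}

\begin{theorem}[Gillibert {\cite[Theorem 1.1]{Gil}}; see also \cite{BM}]
\label{thm:order}
No algorithm decides whether the permutation defined by a given invertible Mealy
automaton has finite order.
\end{theorem}

Gillibert states his theorem for words in the generators of an automaton group.
A Mealy automaton for such a word is given by the usual product construction.

For the rest of this section, fix an invertible Mealy automaton $\cT$ over
$\Lambda$, and let $g$ be its permutation. We also use the transducer $\cE$ with
states $\on$ (initial) and $\off$, and with transitions
\[
(\on,a,a,\on),\qquad(\off,a,b,\off),\qquad(\off,a,b,\on)
\qquad(a,b\in\Lambda).
\]
Take two new symbols $\iota$ and $\diamond$, and put
$\Omega:=\Lambda\cup\{\iota,\diamond\}$. Choose a prime $p\ge2\abs\Lambda+7$, and
identify $\Omega$ with a subset of $\{2,\dots,(p-1)/2\}\subseteq\F$. Then
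$\pm1\notin\Omega$ and $\Omega\cap-\Omega=\emptyset$.

\begin{definition}\label{def:MT}
For $\cR\in\{\cT,\cE\}$, with state set $T$ and initial state $\tau_0$, define the
automaton $\B(\cR)$ as follows. Its states are the tuples
\[
(\eta,\alpha,\beta,z,\tau)\in
\{1,-1\}\times\F^\times\times\F^\times\times\F\times T.
\]
We call $\eta$ the \emph{phase}, $\alpha$ and $\beta$ the \emph{multipliers}, $z$
the \emph{counter} and $\tau$ the \emph{memory}. Its letters are the transitions
of $\cR$, the tuples $(\tau,\diamond,\diamond,\tau)$ for $\tau\in T$, and the
tuple $(\tau_0,\iota,\iota,\tau_0)$. They act by
\[
(\eta,\alpha,\beta,z,\tau)\cdot(\tau_1,a,b,\tau_{-1}):=
\bigl(-\eta,\ \alpha a,\ \beta b,\ z+(1+\eta)(\alpha-\beta),\ \tau_{-\eta}\bigr).
\]
Let $\G$ be the automaton $(\F^\times,\F^\times)$, acting by multiplication. Let
$\K$ have the three states $(1,\yes)$, $(1,\no)$ and $(-1,*)$, whose coordinates
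we again call the phase and the memory. Its letters are $\yes$ and $\no$; the
letter $a$ sends $(-1,*)$ to $(1,a)$, and sends the other two states to $(-1,*)$.

Let $\M(\cT)$ be the automatic algebra of the disjoint union of $\B(\cT)$,
$\B(\cE)$, $\G$ and $\K$, with each letter undefined outside its own automaton.
\end{definition}

\begin{theorem}\label{thm:main}
If $g$ has finite order, then $\M(\cT)$ is $k$-dualizable for some $k$. If $g$ has
infinite order, then $\M(\cT)$ is non-dualizable.
\end{theorem}

As $\M(\cT)$ can be computed from $\cT$, Theorem~\ref{thm:order} gives the
following.

\begin{corollary}\label{cor:main}
It is undecidable whether a finite automatic algebra is dualizable. It is also
undecidable whether it is $k$-dualizable for some $k$.
\end{corollary}

The proof of Theorem~\ref{thm:main} occupies the rest of the section. We shall
view the morphisms into $\B(\cT)$ and $\B(\cE)$ as the edges of a graph, with each
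edge carrying a linear equation in its two ends. Crossing a $\cT$-edge applies
$g$, while the $\cE$-edges provide shortcuts between vertices that carry the same
words. If $g$ has finite order, then the components of the graph have bounded
diameter, and so local solutions can be combined. If $g$ has infinite order, then
we can build a graph with infinite paths and no shortcuts, along which this fails.

Put $\omega:=p(p-1)$. We shall often use the following two facts about the four
automata.
\begin{itemize}
\item[(F1)] The memory of $qa$ depends only on $a$ and the phase of $q$. The other
coordinates of $qa$ do not depend on the memory of $q$.
\item[(F2)] For each word $v$, the word $v^\omega$ changes nothing except the
memory.
\end{itemize}
The first is clear. For the second, note that $v^{p-1}$ fixes the phase and the
multipliers, and adds to the counter an amount that depends only on them. By these
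facts, the four automata satisfy condition (b) of Theorem~\ref{thm:reduce}. They
also satisfy (a), since sending three of them to $\nul$ is an endomorphism of
$\M(\cT)$.

\subsection*{Morphisms as edges}

Let $\U=(U,S)$ be a strongly connected automaton, possibly infinite, and fix
$u_0\in U$. A \emph{phase function} is a map $\eta\colon U\to\{1,-1\}$ with
$\eta(us)=-\eta(u)$; it is determined by $\eta(u_0)$. A \emph{coloring} is a map
$c\colon S\to\Omega$. Two colorings are \emph{similar} if they agree wherever
either takes a value outside $\Lambda$.

An \emph{edge} is a morphism $x$ from $\U$ into $\B(\cT)$ or $\B(\cE)$. Write
$\eta_x,\alpha_x,\beta_x,z_x$ for its first four coordinates on states, and
$c_x,c'_x$ for its second and third coordinates on letters. Then $\eta_x$ is a
phase function, and $c_x$ and $c_x'$ are similar colorings. Dropping the
subscripts, we have
\begin{equation}\label{eq:rec}
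\begin{gathered}
\alpha(us)=\alpha(u)c(s),\qquad\beta(us)=\beta(u)c'(s),\\
z(us)=z(u)+(1+\eta(u))(\alpha(u)-\beta(u)).
\end{gathered}
\end{equation}
A \emph{vertex} is a pair $v=(j,c)\in\{1,-1\}\times\Omega^S$, and it is
\emph{degenerate} if $c$ is constant. We give the set of vertices the product
topology, and define $t_v:=t_c+jt_{-c}$. The \emph{ends} of the edge $x$ are
$v_x:=(\eta_x(u_0),c_x)$ and $v'_x:=(\eta_x(u_0),c'_x)$. Summing \eqref{eq:rec}
along a word $w$ gives
\begin{equation}\label{eq:counter}
z_x(u_0w)-z_x(u_0)=\alpha_x(u_0)\,t_{v_x}(w)-\beta_x(u_0)\,t_{v'_x}(w).
\end{equation}

\begin{claim}\label{cl:prescribe}
If $v$ is degenerate, then $t_v$ vanishes on neutral words. If $V_1,\dots,V_r$ are
disjoint closed sets of non-degenerate vertices and $\kappa_1,\dots,\kappa_r\in\F$,
then there is a neutral word $w$ with $t_v(w)=\kappa_i$ for all $i$ and all
$v\in V_i$.
\end{claim}
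\begin{proof}
The first statement follows from Proposition~\ref{prop:indep}, as
$\pm1\notin\Omega$. For the second, compactness gives a finite non-empty set
$S_0\subseteq S$ such that, after restriction to $S_0$, the sets $V_i$ are still
disjoint and still contain no degenerate vertex. We look for $w$ in $S_0^*$. As
$c$ ranges over the non-constant maps $S_0\to\Omega$, the maps $c$ and $-c$ are all
distinct, because $\Omega\cap-\Omega=\emptyset$. So all the values $t_c(w)$ and
$t_{-c}(w)$ can be prescribed, by Proposition~\ref{prop:indep}. As $p$ is odd, so
can all the values $t_c(w)\pm t_{-c}(w)$.
\end{proof}

We next explain what the memory does. Given a phase function $\eta$ and a coloring
$c$, we define a directed graph, called their \emph{diagram}. Give each $s\in S$
two \emph{ports} $(s,1)$ and $(s,-1)$. Identify
\begin{itemize}
\item $(s,j)$ with $(s',j)$, whenever $Us\cap Us'$ contains a state $u$ with
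$\eta(u)=j$, and
\item $(s,1)$ with $(s,-1)$, whenever $c(s)\notin\Lambda$.
\end{itemize}
The classes of the equivalence relation generated in this way are the
\emph{nodes}. Each $s$ with $c(s)\in\Lambda$ is an \emph{arc} from the node of
$(s,1)$ to the node of $(s,-1)$. A node is \emph{initial} if it contains a port of
a letter colored $\iota$. Similar colorings give the same diagram. A \emph{trail}
is a directed walk $\pi=(s_1,\dots,s_n)$ that starts at an initial node, and we
write $c[\pi]$ for the word in $\Lambda^*$ with symbols $c(s_1),\dots,c(s_n)$.

\begin{claim}\label{cl:trails}\
\begin{enumerate}
\item Let $x$ be an edge and let $\pi$ be a trail in the diagram of $\eta_x$ and
$c_x$. If $x$ maps into $\B(\cT)$, then $c'_x[\pi]=g(c_x[\pi])$. If $x$ maps into
$\B(\cE)$, then $c'_x[\pi]=c_x[\pi]$.
\item Let $\eta$ be a phase function, and let $c$ and $c'$ be similar colorings
with $c[\pi]=c'[\pi]$ for every trail $\pi$. Assume that there are maps
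$\alpha,\beta\colon U\to\F^\times$ and $z\colon U\to\F$ satisfying \eqref{eq:rec}.
Then there is an edge with ends $(\eta(u_0),c)$ and $(\eta(u_0),c')$.
\end{enumerate}
\end{claim}
\begin{proof}
(1): If $x(s)=(\tau_1,a,b,\tau_{-1})$, then label the port $(s,j)$ by $\tau_j$.
For each $u\in Us$ of phase $j$, this label is the memory of $x(u)$. Also, the two
labels coincide if $a\notin\Lambda$. So we have labelled the nodes, and initial
nodes are labelled by the initial state. The images under $x$ of the arcs of $\pi$
are therefore consecutive transitions, starting at the initial state, that read
$c_x[\pi]$ and write $c_x'[\pi]$.

(2): Label a node $\on$ if it can be reached from an initial node, and $\off$
otherwise. Write $\lambda(s,j)$ for the label of the node of $(s,j)$. An arc
leaving a node labelled $\on$ is the last arc of a trail. So $c$ and $c'$ agree on
this arc, and it enters a node labelled $\on$. It follows that
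\[
x(s):=\bigl(\lambda(s,1),c(s),c'(s),\lambda(s,-1)\bigr)
\]
is a letter of $\B(\cE)$, for every $s\in S$. Each state $u$ lies in some set
$Us$, and we put
\[
x(u):=\bigl(\eta(u),\alpha(u),\beta(u),z(u),\lambda(s,\eta(u))\bigr).
\]
By the definition of the nodes, this does not depend on the choice of $s$. By
\eqref{eq:rec}, the map $x$ is a morphism.
\end{proof}

\subsection*{The case of finite order}

Assume that $g$ has finite order $m$. Let $k\ge8m$ be a Helly constant for
$\{\G\}$, which exists by Lemma~\ref{lem:abelian}. By Theorem~\ref{thm:reduce}, it
is enough to show that $k$ is a Helly constant for the set of all four automata.
So let $\U$ be finite, and let $f$ be such that each set of at most $k$ morphisms
has a witness.

We choose our base state $u_0$ to be a witness for all the morphisms into $\G$.
The phase and the multipliers define morphisms $\psi$ into $\G$, and
$f(\psi\circ x)=\psi(f(x))$ for each of them. So $f(x)$ and $x(u_0)$ have the same
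phase and multipliers whenever $x$ is an edge, and have the same phase whenever
$x$ maps into $\K$. We shall correct first the counters and then the memories.

\begin{claim}\label{cl:diameter}
In the undirected graph formed by the vertices and edges, each connected component
has diameter less than $2m$.
\end{claim}
\begin{proof}
Suppose that $v_0,v_1,\dots,v_{2m}$ is a shortest path, and let $c_i$ be the
coloring of $v_i$. The edges of the path have the same phase function $\eta$, and
the colorings $c_i$ are all similar. So they share one diagram. By
Claim~\ref{cl:trails}(1), there are integers $r_i$ such that
$c_i[\pi]=g^{r_i}(c_0[\pi])$ for every trail $\pi$. Two of the $m+1$ integers
$r_0,r_2,\dots,r_{2m}$ are congruent modulo $m$. So there are $i$ and $j\ge i+2$
with $c_i[\pi]=c_j[\pi]$ for every trail $\pi$.

For $i<l\le j$, the edge between $v_{l-1}$ and $v_l$ gives a triple
$(\alpha_l,\beta_l,z_l)$ that satisfies \eqref{eq:rec} for the colorings $c_{l-1}$
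and $c_l$. (If the edge points backwards, then swap its multipliers and negate its
counter.) The ratio $\alpha_{l+1}/\beta_l$ is unchanged by every letter, and so is
constant on $U$. Since \eqref{eq:rec} is preserved when a triple is multiplied by a
non-zero scalar, we can arrange successively that $\alpha_{l+1}=\beta_l$ for
$i<l<j$. Then the triple
\[
(\alpha_{i+1},\ \beta_j,\ z_{i+1}+\dots+z_j)
\]
satisfies \eqref{eq:rec} for $c_i$ and $c_j$. By Claim~\ref{cl:trails}(2), there
is an edge between $v_i$ and $v_j$, which is a contradiction.
\end{proof}

We need a fact from linear algebra, which is proved in the appendix.

\begin{proposition}\label{prop:linear}
Consider a finite system of equations over a field, each of the form $y_v=0$ or of
the form $\alpha y_v-\beta y_{v'}=\gamma$ with $\alpha,\beta\ne0$. Join $v$ to $v'$
for each equation of the second form, and assume that each component of the
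resulting graph has diameter less than $\ell$. If each set of at most $4\ell$
equations has a solution, then so does the whole system.
\end{proposition}

\begin{claim}\label{cl:counters}
There is $u_1\in U$ such that, for every morphism $x$, the states $f(x)$ and
$x(u_1)$ agree except possibly in the memory.
\end{claim}
\begin{proof}
For each edge $x$, let $\gamma_x$ be the counter of $f(x)$ minus $z_x(u_0)$.
Consider the system with one unknown $y_v$ for each vertex, and with equations
\begin{align*}
\alpha_x(u_0)\,y_{v_x}-\beta_x(u_0)\,y_{v'_x}&=\gamma_x&&\text{for each edge }x,\\
y_v&=0&&\text{for each degenerate }v.
\end{align*}
Let $Y$ be a set of at most $8m$ edges. It has a witness, which we can write as
$u_0w'$. Let $v=(j,c)$ be an end of some $x\in Y$. As $f(x)$ and $x(u_0)$ have the
same phase and multipliers, the word $w'$ has even length and $c(w')=1$. So $t_v$
is additive on the powers of $w'$. The word $w:=(w')^{(p-1)^2}$ is neutral, and
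\[
t_v(w)=(p-1)^2t_v(w')=t_v(w').
\]
By \eqref{eq:counter} and Claim~\ref{cl:prescribe}, the values $y_v:=t_v(w)$
satisfy the equations for the edges in $Y$ and for all the degenerate vertices.

By Claim~\ref{cl:diameter} and Proposition~\ref{prop:linear}, the whole system has
a solution $(y_v)$. By Claim~\ref{cl:prescribe}, there is a neutral word $w$ with
$t_v(w)=y_v$ for all $v$. Put $u_1:=u_0w$. The counters are now correct, by
\eqref{eq:counter}, and a neutral word does not change phases, multipliers or
states of $\G$.
\end{proof}

\begin{claim}
The set of all morphisms has a witness.
\end{claim}
\begin{proof}
If $\U$ has no phase function, then every morphism maps into $\G$ and we are done.
Otherwise, let $U_1$ be the set of states with the same phase as $u_1$. Let
$\approx$ be the equivalence relation on $S$ generated by the pairs $(s,s')$ with
$Us\cap Us'\cap U_1\ne\emptyset$.

For each union $Z$ of $\approx$-classes, there is a morphism $x_Z\colon\U\to\K$
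defined as follows. It sends the letters in $Z$ to $\yes$ and the other letters to
$\no$. It sends each $u\in U_1\cap Us$ to $(1,x_Z(s))$, and sends $U\setminus U_1$
to $(-1,*)$. The state $f(x_Z)$ has phase $1$, by Claim~\ref{cl:counters}. In
particular, we have $f(x_S)=(1,\yes)$. If $f(x_{Z\cup Z'})=(1,\yes)$, then a
witness for $\{x_Z,x_{Z'},x_{Z\cup Z'}\}$ shows that $f(x_Z)$ or $f(x_{Z'})$ is
$(1,\yes)$. So $f(x_Z)=(1,\yes)$ for some single class $Z$.

Choose $s\in Z$ and put $u:=u_1s^\omega$. By (F2), the state $u$ still has the
property in Claim~\ref{cl:counters}. Let $x$ be a morphism into $\B(\cT)$,
$\B(\cE)$ or $\K$. By (F1), the memory of $x$ is constant on each set
$U_1\cap Us'$, and hence is constant on $U_1\cap UZ$. This last set contains $u$,
and it contains any witness for $\{x,x_Z\}$. So $x(u)$ and $f(x)$ have the same
memory, and therefore $x(u)=f(x)$.
\end{proof}

This proves the first half of Theorem~\ref{thm:main}.

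\subsection*{The case of infinite order}

Now assume that $g$ has infinite order. Let $\cH$ be the set of maps
$\Lambda^*\to\Lambda^*$ that agree on each finite set with some power of $g$. Under
pointwise convergence, this is a compact group of permutations that preserve
lengths and prefixes.

Let $S$ consist of a letter $e$, a letter $n_\xi$ for each $\xi\in\Lambda^*$, and a
letter $s_\xi$ for each non-empty $\xi\in\Lambda^*$. Let $\tau_0$ be the initial
state of $\cT$. For $h\in\cH$, define letters of $\B(\cT)$ as follows:
\begin{itemize}
\item $x_h(e):=(\tau_0,\iota,\iota,\tau_0)$;
\item $x_h(n_\xi):=(\tau,\diamond,\diamond,\tau)$, where $\tau$ is the state
reached by $\cT$ on reading $h(\xi)$;
\item $x_h(s_\xi)$ is the last transition used by $\cT$ on reading $h(\xi)$.
\end{itemize}
Then $S$ acts on $\cH$-indexed tuples of states of $\B(\cT)$, with $s$ acting in
coordinate $h$ as $x_h(s)$. Let $u_0$ be the constant tuple with value
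$(1,1,1,0,\tau_0)$, and put $U:=u_0S^*$. By (F1) and (F2), we have
$u_0v^\omega e^\omega=u_0$ for each word $v$. So $\U:=(U,S)$ is strongly connected.
Together with the $h$th projection, the map $x_h$ is an edge. These edges and the
maps from Lemma~\ref{lem:homs}(1) show that $\U^\circ\in\ISP{\M(\cT)}$.

Let $c_h$ be the coloring that sends $e$ to $\iota$, each $n_\xi$ to $\diamond$,
and each $s_\xi$ to the last symbol of $h(\xi)$. Put $v_h:=(1,c_h)$. The edge $x_h$
has ends $v_h$ and $v_{gh}$. The map $h\mapsto v_h$ is one-to-one and continuous,
so $V:=\{v_h\mid h\in\cH\}$ is a closed set of non-degenerate vertices.

Call an edge $x$ \emph{active} if $z_x(u_0w)\ne z_x(u_0)$ for some neutral
word $w$.

\begin{claim}\label{cl:active}
An edge $x$ is active if and only if it maps into $\B(\cT)$, satisfies
$\alpha_x(u_0)=\beta_x(u_0)$, and has $(v_x,v'_x)=(v_h,v_{gh})$ for some
$h\in\cH$.
\end{claim}
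\begin{proof}
Since $v_h\ne v_{gh}$, the conditions are sufficient by \eqref{eq:counter} and
Claim~\ref{cl:prescribe}. Now let $x$ be active, with ends $v$ and $v'$. Put
$\alpha:=\alpha_x(u_0)$ and $\beta:=\beta_x(u_0)$.

Let $w$ be a neutral word such that $t_{v_h}(w)$ does not depend on $h$. By
\eqref{eq:counter}, the tuples $u_0w$ and $u_0$ differ only in their memories. So
$u_0we^\omega=u_0$, and therefore $z_x(u_0w)=z_x(u_0)$, by (F2). That is,
\begin{equation}\label{eq:forced}
\alpha t_v(w)=\beta t_{v'}(w).
\end{equation}
We use Claim~\ref{cl:prescribe} to produce such words. As $x$ is active, its ends
are not both degenerate. Prescribe the value $1$ on $V$ and on each non-degenerate
end. Then \eqref{eq:forced} shows that neither end is degenerate and that
$\alpha=\beta$. As $x$ is active, it follows that $v\ne v'$. If $v\notin V$, then
we could prescribe $1$ on $\{v\}$ and $0$ on $V\cup\{v'\}$, contradicting
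\eqref{eq:forced}. So $v\in V$, and similarly $v'\in V$. Say that $v=v_h$ and
$v'=v_{h'}$, where $h\ne h'$.

Now consider the diagram of $\eta_x$ and $c_h$. The state $u_0$ has phase $1$, and
$u_0e$ has phase $-1$. Let $\xi\in\Lambda^*$ and $a\in\Lambda$, and let
$\varepsilon$ be the empty word. Comparing memories in each coordinate, we find
that
\[
u_0e^\omega=u_0n_\varepsilon^\omega,\qquad
u_0n_\xi^\omega=u_0s_{\xi a}^\omega,\qquad
u_0es_{\xi a}^\omega=u_0en_{\xi a}^\omega.
\]
So the node of $n_\varepsilon$ is initial, and $s_{\xi a}$ is an arc from the node
of $n_\xi$ to the node of $n_{\xi a}$. Hence the letters indexed by the non-empty
prefixes of $\xi$ form a trail $\pi$, with $c_h[\pi]=h(\xi)$ and
$c_{h'}[\pi]=h'(\xi)$. As $h\ne h'$, Claim~\ref{cl:trails}(1) shows that $x$ maps
into $\B(\cT)$ and that $h'=gh$.
\end{proof}

By Lemma~\ref{lem:homs}(2), each $x\in D(\U^\circ)$ either sends $U$ to $\nul$ or
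restricts to a morphism into one of our four automata. Define
$f\colon D(\U^\circ)\to M(\cT)$ as follows. If $x$ restricts to an active edge,
then $f(x)$ is obtained from $x(u_0)$ by adding $\alpha_x(u_0)$ to the counter.
Otherwise $f(x):=x(u_0)$.

\begin{claim}
The map $f$ is continuous, and every finite subset of $D(\U^\circ)$ has a witness.
But $f$ is not an evaluation.
\end{claim}
\begin{proof}
The set of active edges is open in $D(\U^\circ)$ by its definition. It is closed by
Claim~\ref{cl:active}, since $\{(v_h,v_{gh})\mid h\in\cH\}$ is compact. On this set
and on its complement, the value $f(x)$ depends only on $x(u_0)$. So $f$ is
continuous.

As $g$ has infinite order, we can work one coset of $\langle g\rangle$ at a time to
choose a function $\kappa\colon\cH\to\F$ with $\kappa(h)-\kappa(gh)=1$ for all $h$.
Let $Y\subseteq D(\U^\circ)$ be finite. By Claim~\ref{cl:prescribe}, there is a
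neutral word $w$ with $t_{v_h}(w)=\kappa(h)$ whenever $v_h$ is an end of an active
edge in $Y$. By \eqref{eq:counter} and Claim~\ref{cl:active}, the word $w$ adds
$\alpha_x(u_0)$ to the counter of $x(u_0)$, for each active $x\in Y$. Apart from
this, it changes only memories. As $u_0=u_0e^\omega$, applying $e^\omega$ restores
the memories, by (F1) and (F2). So $u_0we^\omega$ is a witness for $Y$.

Finally, suppose that $f$ is an evaluation. It must be evaluation at a state, say
$u_0w$. Each edge $x_h$ is active, and so \eqref{eq:counter} gives
\[
t_{v_h}(w)-t_{v_{gh}}(w)=1\qquad\text{for all }h\in\cH.
\]
Choose $n$ so that every index $\xi$ occurring in $w$ has length at most $n$. Let
$m$ be the order of $g$ on the words of length at most $n$. Then $c_{g^m}$ and
$c_{g^0}$ agree on the letters of $w$. Summing the displayed equation over
$h=g^0,\dots,g^{m-1}$ gives $m=0$ in $\F$. But $g$ acts on these words as an element
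of an iterated wreath product of symmetric groups on $\Lambda$. So $m$ divides a
power of $\abs\Lambda!$, which is impossible because $p>\abs\Lambda$.
\end{proof}

By Lemma~\ref{lem:standard}(2), the algebra $\M(\cT)$ is non-dualizable. This
completes the proof of Theorem~\ref{thm:main}.

\begin{remark}
The letters of $\M(\cT)$ overwrite the memory, so they are not permutations. We do
not know whether dualizability is decidable for the automatic algebras in which
every letter is a permutation. Theorem~\ref{thm:comm} decides it when these
permutations commute.
\end{remark}

\section{Appendix}

Here we prove the two results from linear algebra that were postponed.

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
If $c$ is constant with value $a\ne1$ and $w$ is neutral of length $n$, then
$t_c(w)=(a^n-1)/(a-1)=0$.

Now let $S$ be finite, and let $c$ range over the remaining maps. Each $t_c$ is
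additive on neutral words. So the vectors $(t_c(w))_c$, for $w$ neutral, form a
subspace over the prime field $\F$. It is enough to show that, if
$\sum_c\lambda_ct_c$ vanishes on all neutral words, then every $\lambda_c$ is zero.

Let $s,s'\in S$ and $y\in S^*$, and choose a word $y'$ such that $yss'y'$ is
neutral. Then $ys'sy'$ is also neutral, and
\[
t_c(yss'y')-t_c(ys'sy')=c(y)\bigl(c(s)-c(s')\bigr).
\]
So $\sum_c\lambda_c(c(s)-c(s'))\,c(y)=0$ for all $y\in S^*$. Distinct monoid
homomorphisms $S^*\to\F^\times$ are linearly independent, by Dedekind's lemma.
Hence $\lambda_c(c(s)-c(s'))=0$ for all $c$, $s$ and $s'$, and so $\lambda_c=0$
whenever $c$ is non-constant. This leaves only the constant map $1$. Its
coefficient is also zero, as $t_1(s^{p-1})=p-1\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
We can assume that the graph is connected. Choose a root $r$ and a spanning tree in
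which every vertex is at distance less than $\ell$ from $r$. The equations of the
tree express each unknown as an affine function of $y_r$. After substituting, each
remaining equation becomes a linear equation in $y_r$, whose solution set is empty,
a single point or the whole field. If these sets have empty intersection, then some
one or two of them already do. The corresponding equations involve at most four
unknowns. Adding the equations along the tree paths from $r$ to these unknowns, we
obtain an unsolvable set of at most $2+4(\ell-1)$ equations, which is a
contradiction.
\end{proof}

\end{document}
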